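\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ER}{\ensuremath{\exists\mathbb R}}
\newcommand{\NP}{\ensuremath{\mathrm{NP}}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\mathcal P}
\newcommand{\ee}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Approximating the Art Gallery Problem is $\exists\mathbb R$-hard\\ up to a Factor of Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Abrahamsen, Adamaszek, and Miltzow proved that computing the minimum number of guards for a polygon is \ER-complete. We study how much of this hardness survives approximation. For polygons with holes we find the exact threshold: approximation within $2-\ee$ is \ER-hard for every $\ee>0$, whereas approximation within $2$ is in \NP. For simple polygons we prove that approximation within some constant factor greater than $1$ is \ER-hard. We also show that requiring guards to have rational coordinates at most doubles their number, and that the factor $2$ is best possible even for simple polygons.
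\end{abstract}

\section{Introduction}

\subsection{The art gallery problem}

A \emph{polygon} $\poly$ is a closed bounded region with straight edges and rational corners. It may have holes, and it is \emph{simple} if it has none. A point $g$ \emph{sees} a point $p$ if the segment $gp$ lies in $\poly$. A \emph{guard set} is a set of points that together see all of $\poly$. We write $\OPT(\poly)$ for the least size of a guard set, and $\OPT_{\mathbb Q}(\poly)$ for the least size of one with rational coordinates.

For $c\ge1$, the \emph{$c$-gap problem} is to accept a pair $(\poly,k)$ if $\OPT(\poly)\le k$ and to reject it if $\OPT(\poly)>ck$. The art gallery problem is the case $c=1$.

\subsection{The complexity class \ER}

A problem is in \ER\ if it reduces in polynomial time to deciding whether a system of integer polynomial equations and inequalities has a real solution. The class contains \NP\ and is believed to be larger. A gap problem is \emph{\ER-hard} if every problem in \ER\ reduces to it with yes-instances mapped to pairs that must be accepted and no-instances to pairs that must be rejected. It is \emph{in \NP} if some language in \NP\ separates these two kinds of pairs. No gap problem has both properties unless $\NP=\ER$.

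\subsection{Our results and their implications}

Abrahamsen, Adamaszek, and Miltzow~\cite{AAM} proved that the $1$-gap problem is \ER-complete, even for simple polygons with integer corners. One may hope that a few extra guards remove the algebraic difficulty. Our main theorem says how many are needed.

\begin{theorem}\label{thm:main}
For every $\ee>0$, the $(2-\ee)$-gap problem is \ER-hard for polygons with holes and integer corners. The $2$-gap problem is in \NP\ for all polygons.
\end{theorem}

Thus, unless $\NP=\ER$, no discretization with efficiently checkable certificates guarantees a ratio below $2$ for all polygons. For simple polygons we obtain a constant gap, although we do not reach the factor $2$.

\begin{theorem}\label{thm:simple}
There is an $\ee_1>0$ such that the $(1+\ee_1)$-gap problem is \ER-hard for simple polygons with integer corners.
\end{theorem}

For the cost of rational coordinates, we obtain the exact answer with or without holes.

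\begin{theorem}\label{thm:rational}
Every polygon satisfies $\OPT_{\mathbb Q}\le2\,\OPT$. For every $\ee>0$, some simple polygon satisfies $\OPT_{\mathbb Q}>(2-\ee)\,\OPT$.
\end{theorem}

\subsection{Related work}

Stade simplified the reduction of~\cite{AAM} and extended it to guarding only the boundary~\cite{StadePB}. He also showed that guarding the boundary from the boundary is in \NP~\cite{StadeBB}. The two hardness proofs analyze guard sets of exactly the target size.

Eidenbenz, Stamm, and Widmayer~\cite{ESW} proved that approximation is \NP-hard within a constant factor for simple polygons, and within a logarithmic factor for polygons with holes. By Theorem~\ref{thm:main}, the logarithmic bound has no analogue for \ER\ unless $\NP=\ER$. Bonnet and Miltzow~\cite{BM} showed that, under a general position assumption, each guard can be replaced by a constant number of grid points. The ratio $\OPT_{\mathbb Q}/\OPT$ was shown to reach $4/3$ in~\cite{AAMirr}, and $3/2$ by Meijer and Miltzow~\cite{MM}.

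Our two hardness results start from Stade's recent PCP theorem for \ER~\cite{StadePCP}, which gives a small constant gap for systems of equations. Dorfer, Hahn, Kirn, Miltzow, and Vogtenhuber~\cite{DHKMV} transferred that gap to collinearity and order type problems. We know of no earlier \ER-hardness of approximation for guarding, and of no other problem for which the threshold between \ER\ and \NP\ has been determined.

\subsection{Overview of the paper and techniques}

In Section~\ref{sec:upper} we replace each guard by two rational guards with short floating-point descriptions. Replacing a guard by nearby points is the strategy of~\cite{BM}. The new step is to choose a neighborhood that adapts to the arrangement around the guard, which removes all assumptions on the polygon.

Since a doubled guard escapes its algebraic constraints, hardness within $2-\ee$ requires a system that remains unsatisfiable after almost all of its variables are deleted. We construct one in Section~\ref{sec:system}. Encoding reals by integer grids, both additively and multiplicatively, is an idea from~\cite{StadePCP}. Arranging the code in levels, so that any two surviving levels suffice, follows Dinur, Guruswami, Khot, and Regev~\cite{DGKR}.

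In Section~\ref{sec:reduction} we realize this system with one guard per copy of a variable and only four further guards. Nooks, guard segments, and the use of three shadows for a ternary inequality come from~\cite{AAM}. We place them so that a misplaced guard can disable only a bounded number of constraints. Section~\ref{sec:simple} treats simple polygons. There we use Stade's idea~\cite{StadePB} of adding numbers with a freely moving guard that takes part in three nooks.

\section{The $2$-gap problem is in \NP}\label{sec:upper}

Scale $\poly$ so that its $n$ corners are integral. Let the integer $\Delta$ bound its diameter, and put $\tau=1/(100\Delta)$. The set $\mathcal L$ of lines through two corners cuts $\poly$ into convex cells, which we triangulate without new vertices.

A point $g\in\poly$ lies in the relative interior of a simplex $\sigma$ of this triangulation, with vertices $o_0,\dots,o_j$. If $j=0$, then $g$ is a rational point of polynomial bit length. Otherwise, write $g=\sum_i w_io_i$ in barycentric coordinates with $w_0$ largest, and define
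\[
B=\Big\{o_0+\sum_{i\ge1}w_i(1+\theta_i)(o_i-o_0)\;:\;|\theta_i|\le\tau\Big\}.
\]
Throughout $B$, each barycentric coordinate is within a factor $1\pm2\tau$ of its value at $g$. Hence $B$ lies in the relative interior of $\sigma$ and contains no corner. Its diameter is at most $2\tau\Delta$. An affine function $h$ defining a line of $\mathcal L$ does not change sign on $\sigma$, so
\begin{equation}\label{eq:rel}
|h(q)-h(g)|\le2\tau|h(g)|\qquad\text{for all }q\in B.
\end{equation}

\begin{lemma}\label{lem:two}
Suppose that $a,b\in B\setminus\{g\}$ are strictly separated by every line through $g$ and a corner that does not contain $\sigma$. Then, outside finitely many lines, every point seen by $g$ is seen by $a$ or $b$.
\end{lemma}

\begin{proof}
Let $g$ see a point $p$ that lies on no line of $\mathcal L$ and on no line joining $g$ to a corner, to $a$, or to $b$. Suppose that $p$ sees neither $a$ nor $b$. The sides $pg$ and $ga$ of the triangle $pga$ lie in $\poly$, so no edge can cut through this triangle. It therefore contains a corner $r$. Likewise, the triangle $pgb$ contains a corner $r'$. Write
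\[
r=(1-s)p+sa^*,\qquad r'=(1-s')p+s'b^*,
\]
with $a^*\in ga$ and $b^*\in gb$. Neither $p$ nor a point of $B$ is a corner, so $0<s,s'<1$.

If $r=r'$, the line $gr$ strictly separates $p$ from both $a$ and $b$, contrary to the hypothesis. Otherwise, let $h$ define the line $rr'$. Then
\[
\frac{1-s}{s}=-\frac{h(a^*)}{h(p)},\qquad \frac{1-s'}{s'}=-\frac{h(b^*)}{h(p)}.
\]
By~\eqref{eq:rel}, these positive numbers agree within a factor $1\pm5\tau$, and so $|s-s'|\le5\tau$. It follows that $\|r-r'\|\le5\tau\Delta+2\tau\Delta<1$, which is impossible for distinct integer points.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:main} and~\ref{thm:rational}]
If $j=1$, any $a,b\in B$ on opposite sides of $g$ satisfy Lemma~\ref{lem:two}. If $j=2$, then in the coordinates $\theta$ we must avoid at most $n$ lines through the origin. Choose a direction at angle at least $\pi/(2n)$ from all of them, and take the points at distance $\tau/2$ along it and against it. These points remain valid when moved by $\tau/(4n)$. In both cases we can therefore choose the coefficients of $o_i-o_0$ in the form $u\cdot2^{-e}$, where the integer $u$ has $O(\log(n\Delta))$ bits.

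Apply this to every guard of a guard set. The new guards see all of $\poly$ outside finitely many lines. Visibility regions are closed, so they see all of $\poly$. Hence $\OPT_{\mathbb Q}\le2\,\OPT$.

For membership in \NP, suppose that $\OPT\le k$, where we may assume $k\le n$. Fix the simplices containing the guards of an optimal solution. The positive weights $w_i$ that yield a guard set, together with their reciprocals, are described by an existential formula of polynomial length~\cite[Section~2]{AAM}. A nonempty semi-algebraic set with a description of polynomial length has a point of at most doubly exponential norm~\cite{BR}. Thus we may assume that all exponents $e$ have polynomially many bits. The certificate lists the at most $2k$ new guards in this notation.

The witness test of~\cite[Section~2]{AAM}, which allows holes, decides whether given points guard $\poly$. It needs only the signs of polynomially many polynomials of bounded degree in the coordinates. Each value is a sum of boundedly many terms $y\cdot2^{-e}$, with $y$ rational of polynomial bit length. To find its sign, add the terms in order of increasing $e$, discarding any partial sum that is zero. Stop when a nonzero partial sum is followed by a gap in the exponents so large that the remaining terms cannot affect its sign. This takes polynomial time.
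\end{proof}

\section{A system that resists the deletion of variables}\label{sec:system}

\subsection{Tools}

An instance $\Phi$ of ETR-INV~\cite{AAM} is a list of equations $x=1$, $x+y=z$, and $xy=1$ in variables ranging over $[1/2,2]$. We use the following three results.

\begin{theorem}[Stade~\cite{StadePCP}]\label{thm:pcp}
There is an $\ee_0>0$ for which it is \ER-hard to distinguish satisfiable instances of ETR-INV from \emph{far} instances, in which every assignment violates at least an $\ee_0$ fraction of the equations.
\end{theorem}

In a two-prover \emph{projection game}, the two questions and the first prover's answer determine at most one accepted answer of the second prover.

\begin{theorem}[Rao~\cite{Rao}]\label{thm:rao}
For all $\gamma,\gamma'>0$ there is an $h$ such that the $h$-fold parallel repetition of any finite projection game of value at most $1-\gamma'$ has value less than $\gamma$. In particular, $h$ does not depend on the number of possible answers.
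\end{theorem}

\begin{theorem}[Furstenberg and Katznelson~\cite{FK}]\label{thm:fk}
Let $X\subset\mathbb Z^j$ be finite and let $\gamma>0$. If $K$ is large enough, every subset of $[K]^j=\{1,\dots,K\}^j$ of density at least $\gamma$ contains a set $a+nX$ with $n\ge1$ an integer.
\end{theorem}

\subsection{The system}

Let $\eta>0$ be a small number, to be fixed in Section~\ref{sec:reduction}. We express $\Phi$ by \emph{requirements} $(P,I)$, each demanding that a polynomial $P$ take a value in an interval $I$. Each variable $x$ gives the requirement $(x,[\eta/2,2\eta])$. The three kinds of equations give $(x,\{\eta\})$, $(x+y-z,\{0\})$, and $(xy,\{\eta^2\})$. An assignment solves $\Phi$ exactly when $\eta$ times the assignment meets all requirements.

Fix $\delta\in(0,1/10)$ and put $L=\lceil1/\delta\rceil$. Take a complete $L$-ary tree with $L$ levels, with the leaves on level $1$, and let $\nu$ be its number of nodes. The integers $h$, $K_\ell$, and $K'_\ell$ below depend only on $\delta$.

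\paragraph{Samples.}
Give every equation three slots for its variables, repeating a variable if necessary. A uniformly random slot yields a random pair consisting of an equation and a variable. A \emph{sample} $\omega$ is drawn as follows. At each inner node, draw a tuple $Y$ of $h$ independent variables from this distribution. Then, independently for each child $u$, draw a tuple $Q_u$ of $h$ equations conditioned on $Y$. The root receives a fixed tuple. There are polynomially many samples, and each has inverse polynomial probability.

\paragraph{Terms.}
Introduce new variables $w_1,\dots,w_L$. We define the \emph{terms} of each node from the leaves upwards. Let $u$ be on level $\ell$. Let $E_0$ be the list of $4h$ polynomials containing, for each equation of $Q_u$, the variables in its three slots and the polynomial of its requirement. Let $E_1$ be the list of the terms of all proper descendants of $u$, and let $E$ be the two lists together. Put $C=[K_\ell]^{E_1}$. For $c\in C$ and $d\in[K'_\ell]^{C\times E}$, the node $u$ has the term
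\[
G_{c,d}=\frac1{\lambda_c}\Big(w_\ell+\sum_{(\tilde c,H)\in C\times E}d_{\tilde c,H}\,\lambda_{\tilde c}\,H\Big),
\qquad\text{where }\lambda_c=\prod_{F\in E_1}(F+c_F).
\]
A term is identified by its indices $(u,c,d)$, so the set of terms is fixed. Each sample turns each term into a rational function. The \emph{weight} of a term is its probability when we choose a uniform level and then a uniform term on that level.

\paragraph{Constraints.}
For $F\in E_1$ and $G=G_{c,d}$, the following \emph{ternary equations} hold identically:
\begin{align}
G'&=G+nF &&\text{if $G'$ is obtained by increasing $d_{c,F}$ by $n\ge1$,}\tag{A}\\
G'(F+c'_F)&=G(F+c_F) &&\text{if $G'$ is obtained by increasing $c_F$ to $c'_F$.}\tag{M}
\end{align}
Next, let $G$ and $G'$ be functions of terms, possibly from different samples. If $G'-G=nP$ identically, where $(P,I)$ is a requirement and $1\le n\le\max_\ell K'_\ell$ is an integer, we impose the \emph{binary condition} $G'-G\in nI$. If $\Phi$ has a solution, then evaluating all functions at $\eta$ times that solution, with any positive values of the $w_\ell$, satisfies all these constraints.

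\begin{definition}
A \emph{partial solution} consists of a set $S_\omega$ of terms for each sample $\omega$, and a real number $f(G)$ for each rational function $G$ that arises from a term of some $S_\omega$. The values must satisfy the ternary equations within each $S_\omega$ and all binary conditions between functions on which $f$ is defined. The \emph{density} of the partial solution is the expected weight of $S_\omega$.
\end{definition}

\begin{theorem}\label{thm:system}
The constants can be chosen so that, if $\Phi$ is far, every partial solution has density less than $4\delta$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:system}}

Put $m=\lceil2/\delta\rceil$. Choose $h$ by Theorem~\ref{thm:rao} with $\gamma=\delta/(\nu m)^2$ and $\gamma'=\ee_0/3$. The numbers $K_\ell$ and $K'_\ell\ge m^2$ are then chosen level by level, as the next lemma requires. Fix a partial solution. Call a node \emph{good} in $\omega$ if at least a $\delta$ fraction of its terms lie in $S_\omega$.

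\begin{lemma}\label{lem:relations}
Fix the lower levels and a number $R$, and let $K_\ell$ and then $K'_\ell$ be large enough. Let $u$ be a good node on level $\ell$, and put $E'=E_1\cap S_\omega$. Then $f$ satisfies every polynomial identity among the functions of $E'$ that has degree at most $2$, no constant term, and integer coefficients of absolute value at most $R$.
\end{lemma}

\begin{proof}
For at least a $\delta/2$ fraction of the vectors $d$, the set of $c$ with $G_{c,d}\in S_\omega$ has density at least $\delta/2$. By Theorem~\ref{thm:fk}, each such set contains a cube $\prod_F\{c_F,c'_F\}$. Some cube occurs for a set $D$ of vectors $d$ whose density is bounded below independently of $K'_\ell$. Let $C'$ be a face of this cube in which exactly the coordinates in $E'$ vary.

Write the identity as $\sum_{H\in E'}\pi_H\cdot H=0$, where each $\pi_H$ is an affine polynomial evaluated at the functions in $E'$. The products $\prod_{F\in E'}(X_F+c_F)$, for $c\in C'$, form a basis of the multi-affine polynomials in formal variables $X_F$. After multiplying the identity by a nonzero integer, we can thus write
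\[
\pi_H=\sum_{c\in C'}a_{c,H}\prod_{F\in E'}(X_F+c_F)
\]
with integers $|a_{c,H}|\le R'$, where $R'$ is independent of $K'_\ell$. Set all other entries of $a$ to zero. Then $\sum a_{c,H}\lambda_cH=0$ identically. By Theorem~\ref{thm:fk}, the set $D$ contains a grid $d^0+n\{-R',\dots,R'\}^{C\times E}$.

Put $\bar\lambda_c=\prod_{F\in E'}(f(F)+c_F)$. By (M), for $d\in D$ the number $B(d)=\bar\lambda_cf(G_{c,d})$ is the same for all $c\in C'$. By (A), a step of length $n$ in the grid along a coordinate $(c,H)\in C'\times E'$ increases $B$ by $n\bar\lambda_cf(H)$. The terms $G_{c,d^0}$ and $G_{c,d^0+na}$ have the same function, and hence the same value under $f$. Therefore
\[
0=B(d^0+na)-B(d^0)=n\sum_{c,H}a_{c,H}\bar\lambda_cf(H),
\]
which is the required identity for $f$.
\end{proof}

\paragraph{Labels.}
Call a node \emph{checked} if it is good and has a good proper ancestor. Let $u$ be checked, on level $\ell$, and let $P$ be in its list $E_0$. Varying only the coordinate $d_{c,P}$ partitions the terms of $u$ into progressions of length $K'_\ell$ and difference $P$. As $K'_\ell>1/\delta$, one of them contains two terms $G,G'\in S_\omega$, say with $G'-G=nP$. Define
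\[
\varphi(P)=\frac{f(G')-f(G)}n.
\]
Apply Lemma~\ref{lem:relations} to the good ancestor, with $R$ large in terms of the lower levels. It shows that $\varphi(P)$ depends only on the polynomial $P$. The value is the same for every choice of the pair, and also for pairs taken from a good sibling of $u$. The lemma further gives
\[
\varphi(x+y-z)=\varphi(x)+\varphi(y)-\varphi(z),\qquad\varphi(xy)=\varphi(x)\varphi(y).
\]
By the binary conditions, $\varphi/\eta$ assigns values in $[1/2,2]$ to the variables of $Q_u$ and satisfies its equations. We call this assignment the \emph{label} of $u$ in $\omega$.

Let $\omega_u$ be the part of $\omega$ in the subtree of $u$. It determines the functions of the terms of $u$. We claim that fewer than $m$ labels occur among the samples with a given $\omega_u$. If the sets $S_\omega$ of two such samples share more than a $1/K'_\ell$ fraction of the terms of $u$, then they share a pair $G,G'$ for every $P$, and the labels coincide. So $m$ different labels would give $m$ sets of density at least $\delta$ with pairwise intersections of density at most $1/m^2$. Their union would have density greater than $2-1/2$, which proves the claim.

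\paragraph{Two checked siblings.}
Suppose that the density is at least $4\delta$. Consider a sample in which no two siblings are checked. On a random path from the root to a leaf, each step after the first good node enters a good node with probability at most $1/L$. The expected number of good nodes on the path is thus at most $2$, and $S_\omega$ has weight at most $\delta+2/L\le3\delta$. Consequently, some two siblings are checked with probability at least $\delta$. Fix siblings $u,u'$ that are both checked with probability at least $\delta/\nu^2$.

\paragraph{The game.}
Choose a random slot. Ask the first prover for a satisfying assignment to its equation, and the second prover for the value of its variable. Accept if they agree. If $\Phi$ is far, this projection game has value at most $1-\ee_0/3$, for any finite sets of answers in $[1/2,2]$.

In the $h$-fold repetition, the provers receive tuples $Q$ and $Y$. The first prover sets $Q_u=Q$, draws the rest of $\omega_u$, and answers with a uniformly random label among those occurring for $\omega_u$, if there is one. The second prover draws $\omega_{u'}$ conditioned on $Y$, chooses a random label for $\omega_{u'}$ in the same way, and answers with its values on $Y$. The triple $(\omega_u,Y,\omega_{u'})$ is distributed as in a random sample. With probability at least $\delta/(\nu m)^2$, both nodes are checked in that sample and both provers have chosen the actual labels. These labels agree on $Y$. Only finitely many answers are used, so this contradicts the choice of $h$. \qed

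\section{Reduction to the art gallery problem}\label{sec:reduction}

\subsection{Notation and overview of the construction}

We use coordinates $(t,z)$, with the $z$-axis vertical. Our polygons consist of a convex \emph{hall}, with pockets attached to its floor and ceiling and, in this section, small obstacles inside. The hall contains $N$ \emph{sites} $v_i=(t_i,z_i)$ with distinct $t_i$. One guard is meant to stand very close to each site. A site is \emph{upright} if its guard must be on the vertical line through it, and \emph{free} otherwise.

A \emph{gadget} has at most three sites and at most three \emph{axes}, which are lines that are neither vertical nor horizontal. It is built within a prescribed distance $\alpha$ of a few points, its \emph{anchors}. It has one or more \emph{cavities}, which belong to the polygon and contain its \emph{critical region}. The gadget \emph{imposes} a condition if the following hold for some tolerance $\mu>0$, provided that nothing else is built near its axes.
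\begin{itemize}
\item[(G1)] Guards within distance $\mu$ of its sites that satisfy the condition see its cavities entirely.
\item[(G2)] If such guards violate the condition, they miss a point of the critical region.
\item[(G3)] The critical region can be seen only from within distance $\alpha$ of the axes.
\end{itemize}

We choose small numbers in a bounded number of rounds. Every demand on such a number is a first-order statement of bounded length about boundedly many earlier numbers. By quantifier elimination and root bounds, $2^{-B^{O(1)}}$ is small enough when the earlier numbers have at most $B$ bits. Hence all coordinates can be computed in polynomial time. At the end we clear denominators to make them integral.

\subsection{The pair gadget}

\begin{lemma}\label{lem:nook}
Let $u,v$ be sites above the line $z=0$ that differ in both coordinates, and let $o$ be the point where the line $uv$ meets $z=0$. Arbitrarily close to $o$ there are pivots $(p,0)$ and $(p',0)$ with the following property. Put $m=(t-p)/z$ and $m'=(t-p')/z$. For any $a,a'>0$ and all small $|\kappa|$, a convex cavity below the segment between the pivots, called a \emph{nook}, imposes
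\[
a\big(m(g)-m(u)\big)-a'\big(m'(g')-m'(v)\big)\ge\kappa
\]
on guards $g$ near $u$ and $g'$ near $v$. Its axis is the line $uv$. A second nook, disjoint from the first and with its own pivots, imposes an inequality of this form with $\le$. Small changes of $a,a',\kappa$ do not affect the tolerance.
\end{lemma}

\begin{proof}
Choose a point $\chi$ near $o$, below $z=0$ and off the axis. Let $\chi u$ and $\chi v$ cross $z=0$ at $(p,0)$ and $(p',0)$. One side of the axis gives $p<p'$, and we treat this case. The other side gives the second nook by exchanging $u$ and $v$.

Put $\kappa^*=am(u)-a'm'(v)+\kappa$. The line $a(t-p)-a'(t-p')=\kappa^*z$ passes through $\chi$ when $\kappa=0$, and both pivots lie strictly on one side of it. Let the nook be the convex hull of the pivots and a short piece of this line around $\chi$. Its points with $z<0$ satisfy $am-a'm'\le\kappa^*$, and near $\chi$ this inequality describes the nook.

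The nook lies on one side of the line through $g$ and $(p',0)$. So $g$ is obstructed only at $(p,0)$, and it sees exactly the points $q$ of the nook with $m(q)\le m(g)$. Similarly, $g'$ sees those with $m'(q)\ge m'(g')$. An unseen point therefore satisfies
\[
\kappa^*\ge am(q)-a'm'(q)>am(g)-a'm'(g').
\]
Conversely, if $\kappa^*>am(g)-a'm'(g')$, the two shadow lines cross inside the nook near $\chi$, and there are unseen points next to the crossing. Take a small neighborhood of $\chi$ in the nook as the critical region. It sees out only through a wedge that tends to a ray of the axis as $\chi\to o$.
\end{proof}

A \emph{pair gadget} consists of the nooks built for one pair of sites, and $o$ is its anchor. For upright sites we have $m(g)=(t_u-p)/z(g)$ and $m'(g')=(t_v-p')/z(g')$, where the two numerators have the same sign. Suppose that each of the two guards encodes an increasing affine function of $1/z$. Then a pair gadget can bound the difference of the encoded values from above and below, by any numbers close to its value at the sites.

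\subsection{The triple gadget}

Set all variables of $\Phi$ to zero. Let $s(G)$ be the value of a term $G$ when each $w_\ell$ equals a constant $W_\ell$, and let $b(G)$ be its value when each $w_\ell$ equals a constant $\Omega_\ell$. These values do not depend on $\Phi$ or on the sample. We choose $W_1,\Omega_1,W_2,\Omega_2,\dots$ in this order, each sufficiently large. In particular, $\sigma(G):=b(G)-s(G)$ is positive, and $s(G)>s(F)+K_\ell$ whenever $G$ is on level $\ell$ and $F$ is on a lower level.

A site $v_i$ for the term $G$ is upright and lies close to the \emph{reference position} $(\sigma(G),1)$. A guard at $(t_i,z)$ encodes the value $s_i+\sigma_i/z$, where $s_i=s(G)$ and $\sigma_i=\sigma(G)z_i$. The site itself thus encodes $b(G)$.

Consider a ternary equation, and let $v_1,v_2,v_3$ be sites for $F,G,G'$. Write the equation as $\Psi(F,G,G')=0$, where
\[
\Psi=G'-G-nF\qquad\text{or}\qquad\Psi=G'(F+c')-G(F+c)\quad\text{with }c<c'.
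\]

\begin{lemma}\label{lem:triple}
If the sites are close enough to their reference positions, then each of $\Psi\le0$ and $\Psi\ge0$ can be imposed by a gadget with three axes and four anchors. No anchor lies on the vertical line through $v_1$, $v_2$, or $v_3$. The anchors are rational functions of the sites and commute with the maps $(t,z)\mapsto(at+a',z)$.
\end{lemma}

\begin{proof}
\emph{The pivots.} Translate so that $t_1=0$. The surface $\Psi=0$ contains the line
\begin{equation}\label{eq:line}
y\mapsto(s_1+\sigma_1y,\;s_2+\beta y,\;s_3+\beta'y).
\end{equation}
For (A), this holds whenever $\beta'=\beta+n\sigma_1$, and we fix the constant $\beta$ below. For (M), it holds with $\beta=\beta'=\sigma_1s_2/(s_1+c')=\sigma_1s_3/(s_1+c)$. Define
\[
p=\frac{t_2\beta}{\beta-\sigma_2},\quad p'=\frac{t_3\beta'}{\beta'-\sigma_3},\quad
\Gamma=s_2+\frac{\beta(1-t/p)}z,\quad\Gamma'=s_3+\frac{\beta'(1-t/p')}z .
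\]
The function $\Gamma$ is constant on lines through $r_2=(p,0)$, and on the line $t=t_2$ it equals the encoded value. The same holds for $\Gamma'$, the point $r_3=(p',0)$, and the line $t=t_3$.

For a fixed number $F$, the function $z\Psi(F,\Gamma,\Gamma')$ is affine in $(t,z)$. By~\eqref{eq:line} with $y=1/z$, it vanishes at the point of the line $t=0$ that encodes $F$. It also vanishes at a point $r_1$ that is independent of $F$. For (A), this is the point of $z=0$ where $z\Gamma=z\Gamma'$. For (M), it is the point where $\Gamma=\Gamma'=0$. The values $b(F),b(G),b(G')$ satisfy $\Psi=0$, so the three lines $v_ir_i$ meet in a point $\chi$. These lines are the axes, and $r_1,r_2,r_3,\chi$ are the anchors.

\emph{Their positions.} We show that $-1<z(\chi)<0$, that each $r_i$ lies strictly between $v_i$ and $\chi$, and that no anchor has $t$-coordinate $t_1$, $t_2$, or $t_3$. By continuity it suffices to consider the reference positions. There $t_2=\sigma_2-\sigma_1$, $t_3=\sigma_3-\sigma_1$, and
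\[
\frac1{z(\chi)}=1-\frac{\sigma_2-\sigma_3}{p-p'},\qquad t(\chi)=p+(t_2-p)z(\chi).
\]
Let $\Omega=\Omega_\ell\to\infty$, where $\ell$ is the level of $G$. Then $\sigma_2$ and $\sigma_3$ grow linearly in $\Omega$, while $\sigma_1,s_1,s_2,s_3$ stay fixed.

For (A), choose $\beta$ so that $\beta'=\sigma_1-\sigma_2-1$ at the reference positions. Put $J=\sigma_2-\beta=\sigma_3-\beta'=2\sigma_2+O(1)$. Then $p-p'=-n\sigma_1/J$ and $1/z(\chi)=1-J$. All pivots lie on $z=0$. All anchors have $t=\sigma_2/2+O(1)$, whereas $t_1=0$ and $t_2,t_3=\sigma_2+O(1)$.

For (M), we have $\beta>\sigma_1$ and $s_2>s_3$, and $\sigma_2-\sigma_3$ is positive of order $\Omega$. Both $p$ and $p'$ tend to $-\beta$, and
\[
p-p'=\frac{\beta(\beta-\sigma_1)(\sigma_2-\sigma_3)}{(\beta-\sigma_2)(\beta-\sigma_3)}
\]
is positive of order $1/\Omega$. Thus $z(\chi)$ is negative of order $1/\Omega^2$. Moreover,
\[
z(r_1)=-\frac{\beta(p-p')}{ps_2-p's_3}
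\]
is positive of order $1/\Omega$. All anchors tend to $(-\beta,0)$, which is to the left of the three sites. This settles both cases.

\emph{The shadows.} We impose $\Psi\le0$; reversing the three sides chosen below gives $\Psi\ge0$. At each $r_i$, place a small triangular obstacle with a vertex at $r_i$ and otherwise strictly on one side of the axis. Let guards near the sites encode $F,G,G'$. Near $\chi$, the obstacle at $r_i$ hides from the $i$th guard exactly one open side of the line through that guard and $r_i$. Choose the sides so that the hidden regions are
\[
\Psi(F,\Gamma,\Gamma')>0,\qquad\Gamma>G,\qquad\Gamma'<G'.
\]
Since $\Psi$ decreases in its second argument and increases in its third, these regions have a common point if and only if $\Psi(F,G,G')>0$. In that case they intersect in a small triangle near $\chi$.

\emph{The shield.} It remains to hide $\chi$ from other guards. Fix a nearly horizontal direction, called \emph{level}, that is flatter than the axes. The cavity is a triangle with $\chi$ in its interior. Its top side is level, and its two lower sides are flatter than the axes. Enclose the lower sides in a V-shaped obstacle whose convex hull is the union of the obstacle and the cavity. Points near $\chi$ now see out of the cavity only in directions that are bounded away from level, by an angle that depends on the shape of the cavity but not on its size.

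The axes split these directions into four intervals. Block them by four thin level plates at heights $\rho,2\rho,3\rho,4\rho$ above $\chi$, leaving only a tiny angle open around each axis. Choose $\rho$ and this angle small in terms of $\alpha$. Then make the cavity so small that the plates and the V do not obstruct any segment from a point near a site to the cavity. A sufficiently small disc around $\chi$ is a critical region satisfying (G1)--(G3).
\end{proof}

\subsection{General position}

\begin{lemma}\label{lem:generic}
Consider pair and triple gadgets whose sites may be chosen in given small boxes. Suppose that two gadgets share at most one site, and that no three triple gadgets pairwise share three different sites. In polynomial time we can choose the sites so that the following hold.
\begin{itemize}
\item[(P1)] No site lies on an axis of a gadget to which it does not belong.
\item[(P2)] No anchor lies on an axis of another gadget, or on the vertical line through a site.
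\item[(P3)] If three gadgets of the same kind have axes through a common point, then this point lies on the vertical line through one of their sites.
\end{itemize}
\end{lemma}

\begin{proof}
Each possible failure is the vanishing of a polynomial of bounded degree in boundedly many coordinates. We can avoid all of these polynomials that are not identically zero, by choosing one coordinate at a time from a grid of polynomial size. In the same way we give the sites distinct $t$-coordinates and distinct heights.

Stretch the $t$-coordinates of the sites of one gadget about one of its sites $v$. This moves each of its anchors horizontally. It also moves each of its axes off any given point that is not on the vertical line through $v$. Taking $v$ to be the shared site, if there is one, shows that the polynomials for (P1) and (P2) are not identically zero.

For (P3), three pair gadgets forming a triangle have no common point on their axes, by (P1). In every other case, one of the three gadgets shares at most one site $v$ with the other two. The axes of the other two are distinct by (P2), and they stay fixed when we stretch the first gadget about $v$. So if three axes are concurrent identically, their common point lies on the vertical line through $v$.
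\end{proof}

\subsection{Forcing guards to the sites}

A \emph{spike} is a thin triangular pocket in the floor or ceiling. Its tip is visible only from the cone spanned by its sides. Any point of the hall in that cone sees the whole spike, provided that the cone avoids the obstacles. Choose disjoint open vertical \emph{strips} around the sites and an integer $D\ge4$. For each site we add the following.
\begin{itemize}
\item A ceiling spike whose cone contains the site and stays inside its strip. If the site is upright, one side of this cone is on the vertical line through the site. In that case we also add a floor spike, with its cone in the strip, that has a side on the same line and opens to the other side of it. Only points on the line see both tips.
\item $D$ \emph{aimed} ceiling spikes whose cones contain the site in their interiors.
\item Optionally, for an upright site, \emph{bounding} spikes. Such a spike is like an aimed one, but one side crosses the vertical line at a prescribed point very near the site. It enforces an upper or a lower bound on the height of the guard.
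\end{itemize}
We regard aimed and bounding spikes as a third kind of gadget, with the tip as critical region. Their axes are steep lines through the site. We choose these one at a time, preserving (P1)--(P3).

Now choose $\alpha$ so small that (P1) and (P2) hold with a margin of $3\alpha$. By compactness we can also ensure that no point of the polygon is within $\alpha$ of the axes of three gadgets of one kind, unless it is in the strip of one of their sites. Build the pair and triple gadgets, and let $\mu<\alpha$ be a common tolerance. Make the spikes so thin that the vertical cone of a site meets each of its aimed cones only within distance $\mu$ of the site. The number $\eta$ is chosen last. All intended guard positions will be within $O(\eta)$ of the sites, so the intended guards see all spikes.

Given a guard set, call a site \emph{regular} if its strip contains exactly one guard, and this guard sees the tip of one of the site's aimed spikes. We call that guard regular too. It is within $\mu$ of the site, and on its vertical line if the site is upright. Call a gadget \emph{spoiled} if a guard outside the strips of its sites sees part of its critical region. By (G2), an unspoiled gadget with regular sites has its condition satisfied.

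\begin{lemma}\label{lem:count}
Every guard set has $N+x$ guards for some $x\ge0$. At most $\big(1+\frac4{D-2}\big)x$ sites are irregular, and at most $24x$ gadgets are spoiled.
\end{lemma}

\begin{proof}
Every strip contains a guard. Hence at most $x$ strips contain more than one, and all but at most $2x$ guards are alone in a strip. Let $y$ be the number of irregular guards that are alone in a strip. By (P1) and (G3), regular guards spoil nothing. Each of the at most $2x+y$ other guards spoils at most two gadgets of each kind. At the sites of the $y$ guards, all $D$ aimed spikes are spoiled. Thus $Dy\le2(2x+y)$, which gives $y\le4x/(D-2)\le2x$. Both bounds follow.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of the hardness in Theorem~\ref{thm:main}]
We may assume $\ee<1$. Apply Theorem~\ref{thm:system} with $\delta=\ee/40$. Put $\Lambda=288/\ee$, and choose $D$ with $4/(D-2)\le\ee/4$.

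\emph{Clusters.} A \emph{cluster} contains sites for every term, in numbers proportional to the weights. Each term has between $M$ and $\theta M$ sites, where $\theta$ is a constant and $M$ is a much larger constant. For each of the two inequalities of each ternary equation, we select a family of triples of sites for its terms, with the following properties.
\begin{itemize}
\item[(i)] No two selected triples share two sites, and no three pairwise share three different sites.
\item[(ii)] Any three sets of at least $\delta M$ sites, one set for each of the three terms, span more than $\Lambda\theta M$ triples of the family.
\end{itemize}
To see that such families exist, select each triple for each family with probability $M^{-1.9}$. The expected count in (ii) is at least $\delta^3M^{1.1}$. By the Chernoff bound and a union bound over $2^{O(M)}$ choices, all counts are at least half of this with high probability. The expected number of violations of (i) is $O(M^{0.3})$, and we delete a triple from each. The resulting cluster is a fixed finite object.

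Let $1/Z$ be the least probability of a sample. For each sample $\omega$, take $\lceil Z\Pr(\omega)\rceil$ clusters. Each site now has a rational function. Give each selected triple in each cluster a triple gadget for its inequality. Give a pair gadget to any two sites whose functions are equal or are subject to a binary condition. It imposes equality, or the strongest upper and lower bounds among those conditions. Such sites have equal values of $s$ and of $b$, and the bounds are $O(\eta)$, so Lemma~\ref{lem:nook} applies. The sites of a triple have three different values of $s$, so Lemma~\ref{lem:generic} applies as well. We carve the nooks of each pair gadget into a small rectangular obstacle with its top side on $z=0$.

\emph{The hall.} Choose a tiny $\iota$ such that $\zeta=z+\iota t$ takes distinct values at the anchors of all pair and triple gadgets. Use the lines on which $\zeta$ is constant as the level direction in Lemma~\ref{lem:triple}. When the gadgets are small enough, the convex hulls of the obstacles have pairwise disjoint ranges of $\zeta$. The hall is the parallelogram $|\zeta|\le2$, $|t|\le T'$. All sites, obstacles, and spikes lie in some range $|t|\le T$, and we take $T'$ much larger than $T$.

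The four corners of the hall see every point $p$ of the hall outside the interiors of these hulls. This is clear if $|t(p)|>T$. Otherwise, the four segments from $p$ to the corners are so nearly level that together they meet at most one hull. Some closed half-plane with $p$ on its boundary avoids the interior of that hull, and this half-plane contains a corner.

\emph{Satisfiable instances.} Put $k=N+4$. Evaluate all functions at $\eta$ times a solution of $\Phi$, with $w_\ell=\Omega_\ell$, and place a guard encoding the result at each site. These guards see all cavities and spikes. With the four corners they guard $\poly$, so $\OPT(\poly)\le k$.

\emph{Far instances.} Suppose that there is a guard set of size at most $(2-\ee)k$. As $M$ is large, we have $x\le(1-3\ee/4)N$ in Lemma~\ref{lem:count}. So at least $\ee N/2$ sites are regular. At most $72N/\Lambda=\ee N/4$ sites belong to more than $\Lambda$ spoiled gadgets. Call a regular site \emph{clean} if it belongs to at most $\Lambda$ spoiled gadgets. At least $\ee N/4$ sites are clean.

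For each sample, keep a cluster with the most clean sites. Since
\[
Z\Pr(\omega)\le\lceil Z\Pr(\omega)\rceil\le2Z\Pr(\omega),
\]
the expected fraction of clean sites in the kept cluster is at least $\ee/8=5\delta$. Let $S_\omega$ consist of the terms for which at least a $\delta$ fraction of the sites in that cluster are clean. The expected weight of $S_\omega$ is at least $4\delta$.

A function arising from some $S_\omega$ has at least $\delta M>2\Lambda+2$ clean sites. Any two of its clean sites are therefore joined to a third by unspoiled pair gadgets. So they all encode one value, which we call $f(G)$. Each binary condition between two such functions is enforced by an unspoiled gadget between clean sites.

Finally, consider a ternary equation within $S_\omega$. At most $\Lambda\theta M$ spoiled gadgets contain a clean site of its first term in the kept cluster. By (ii), each of its two inequalities is enforced by an unspoiled gadget on three clean sites. We have found a partial solution of density at least $4\delta$, contradicting Theorem~\ref{thm:system}. The result now follows from Theorem~\ref{thm:pcp}.
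\end{proof}

\section{Simple polygons}\label{sec:simple}

In this section the hall is a wide rectangle with floor $z=0$ and ceiling $z=1$, and there are no obstacles. Nooks are attached to the floor, or by reflection to the ceiling, so a pair gadget may have two anchors. The polygon is simple, and any guard in the hall sees the whole hall. Lemmas~\ref{lem:generic} and~\ref{lem:count} apply unchanged.

A guard at height $z$ at an upright site $v_i$ now encodes
\[
\xi=\frac{1/z-1}{1/z_i-1}.
\]
Then $\xi$ is an increasing affine function of $1/z$, and $1/\xi$ is an increasing affine function of $1/(1-z)$. Thus floor nooks compare the quantities $\Delta=\xi-1$, and ceiling nooks compare the quantities $\bar\Delta=1/\xi-1$.

\begin{lemma}\label{lem:free}
Let $v_1,v_2,v_3$ be upright sites near $(1,\frac12),(2,\frac12),(3,\frac12)$, let $a>0$, and let $|\kappa|$ be small. One free site near $(0,\frac14)$ and three nooks enforce $\Delta_1+\Delta_3\ge a\Delta_2+\kappa$, in the sense that the free guard can satisfy the three nooks exactly when this inequality holds. The same is true with $\le$, and with $\bar\Delta$ in place of $\Delta$.
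\end{lemma}

\begin{proof}
Join the free site to each $v_j$ by a floor nook, and let $(p_j,0)$ be the pivot of the free guard. Let $y_j$ be the change in $(t-p_j)/z$ when this guard leaves its site. As $p_2$ lies between $p_1$ and $p_3$, we have $y_2=\lambda_1y_1+\lambda_3y_3$ for some constants $\lambda_1,\lambda_3>0$. Each $v_j$ is to the right of its pivot, so Lemma~\ref{lem:nook} lets us impose
\[
\lambda_1y_1\le\Delta_1,\qquad\lambda_3y_3\le\Delta_3,\qquad y_2\ge a\Delta_2+\kappa.
\]
These imply the inequality. Conversely, $(y_1,y_3)$ are local coordinates for the free guard, so it can meet the first two conditions with equality. For $\le$, reverse all three conditions. For $\bar\Delta$, use ceiling nooks. Each $v_j$ is then to the left of its pivot, so we negate all $y_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Let $\Phi$ have $m$ equations, and take $D=4$. Each occurrence of a variable $x$ gets an upright site, meant to encode $\xi=1+\eta x$. Two bounding spikes enforce $x\in[1/2,2]$, or $x=1$ if that is the equation. Every two occurrences of the same variable are made equal by a pair gadget.

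For $x+y=z$, let $v_1,v_3,v_2$ be the sites of $x,y,z$, and enforce $\Delta_1+\Delta_3=\Delta_2$ by applying Lemma~\ref{lem:free} twice. For $xy=1$, let $v_1,v_3$ be the sites of $x,y$, add an upright site $v_2$, and use four free sites to enforce
\[
\Delta_1+\Delta_3=\Delta_2-\eta^2,\qquad\bar\Delta_1+\bar\Delta_3=(1-\eta^2)\bar\Delta_2-\eta^2.
\]
With $S=\eta(x+y)$, the first equation says that $\xi_2=1+S+\eta^2$. The second then reads
\[
\frac{2+S}{1+S+\eta^2xy}=\frac{2+S}{1+S+\eta^2},
\]
which holds exactly when $xy=1$. There are $N\le7m$ sites. If $\Phi$ is satisfiable, $N$ guards suffice.

Now let $\Phi$ be far, and consider a guard set of size $N+x'$. For each variable, choose as its \emph{reference} a regular occurrence with unspoiled bounding spikes, and read the value of the variable from it. If there is none, use the value $1$. An equation can be violated only in one of three ways: one of its sites is irregular, one of its own gadgets is spoiled, or the gadget joining one of its occurrences to the reference is spoiled. Each irregular site or spoiled gadget accounts for at most one equation. Lemma~\ref{lem:count} gives $\ee_0m\le27x'$, and so $x'\ge\ee_0N/189$. We may take $\ee_1=\ee_0/200$.
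\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:rational}]
Take $N$ upright sites in general position. Put $a_i=1+\eta i$ and $n_i=a_i^2-2\eta^2$. For every $i\ne j$, let a pair gadget with four nooks impose
\[
\xi_i-\xi_j=a_i-a_j,\qquad\frac{n_i}{\xi_i}-\frac{n_j}{\xi_j}=a_i-a_j.
\]
Writing $\xi_i=a_i+u$ and $\xi_j=a_j+u$, the second equation simplifies to $u^2=2\eta^2$. The values $\xi_i=a_i+\eta\sqrt2$ satisfy all gadgets, so $\OPT\le N$.

In a rational guard set of size $N+x\le2N$, the gadget between any two regular sites must be spoiled. By Lemma~\ref{lem:count} there are at most $24N$ spoiled gadgets, and hence only $O(\sqrt N)$ regular sites. The same lemma gives
\[
\Big(1+\frac4{D-2}\Big)x\ge N-O(\sqrt N).
\]
Taking $D$ and then $N$ large yields $\OPT_{\mathbb Q}>(2-\ee)N$.
\end{proof}

\section{Concluding remarks}

We have not determined the threshold for simple polygons. By Theorems~\ref{thm:main} and~\ref{thm:simple}, it lies in the interval $(1,2]$ unless $\NP=\ER$. Holes are essential to our triple gadget, which checks a ternary inequality without a guard of its own. In Section~\ref{sec:simple} every ternary inequality costs a guard, and doubling only those guards disables all of them. Is the $(2-\ee)$-gap problem \ER-hard for simple polygons?

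The rational guards of Section~\ref{sec:upper} have short floating-point descriptions, but their denominators may have exponentially many bits. It would be interesting to know whether $2\,\OPT$ guards of polynomial bit length always suffice.

\end{document}
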